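\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\Per}{\operatorname{Per}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{A spectral L'Huilier inequality for the attractive Robin Laplacian on equiangular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lowest eigenvalue of the Laplacian with attractive Robin boundary conditions on convex polygons of fixed area. For every number of sides and every negative boundary parameter, we prove that the regular polygon is the unique maximiser among the polygons whose outward normals are among its own, in particular among equiangular polygons. Letting the number of sides tend to infinity gives Bareket's inequality for convex planar domains. The proof needs no explicit formula for the ground state of the regular polygon.
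\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\Real^2$ be a bounded Lipschitz domain with outward unit normal~$n$, and let $\alpha\in\Real$. The lowest eigenvalue of the problem $-\Delta u=\lambda u$ in $\Omega$, $\partial_nu+\alpha u=0$ on $\partial\Omega$, is
\begin{equation}\label{var}
\lambda_1^\alpha(\Omega)=\inf_{0\ne u\in H^1(\Omega)}
\frac{\int_\Omega|\nabla u|^2+\alpha\int_{\partial\Omega}u^2}{\int_\Omega u^2}\,.
\end{equation}
We are concerned with the attractive case $\alpha<0$, where the eigenvalue is negative and one looks for the shape of given area that maximises it.

Bareket~\cite{B} conjectured that this shape is the disk. Freitas and Krej\v{c}i\v{r}\'ik~\cite{FK} confirmed this at weak coupling and disproved it at strong coupling by means of annuli. Dai, Sun and Zhang~\cite{DSZ} have recently found the exact threshold. The conjecture was reformulated for simply connected or convex domains in~\cite{AFK}; see~\cite{FNT,GKP} for local and weak-coupling results. Under a perimeter constraint the ball is optimal for all $\alpha<0$, see~\cite{AFK,BDF}.

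The polygonal version of the problem reads as follows.

\begin{Conjecture}\label{conj}
For every $N\ge3$ and every $\alpha<0$, the regular $N$-gon maximises $\lambda_1^\alpha$ among all $N$-gons of the same area.
\end{Conjecture}

Its Dirichlet and repulsive counterparts have just been settled~\cite{Li,Wang,PS}. In the attractive case, Krej\v{c}i\v{r}\'ik, Lotoreichik and Vu~\cite{KLV} proved that the equilateral triangle is a local maximiser for small $|\alpha|$. They also obtained the inequality for each fixed triangle at small and at large couplings. Quadrilaterals were treated in a similar way in~\cite{CL}, and maximisers are known to exist in a relaxed class~\cite{CCP}. The closest result valid for all couplings is due to Laugesen~\cite[Thm.~3.1]{L}: the square is optimal among rectangles. The results of \cite{KLV,CL,L} use the explicit ground states of the equilateral triangle and of the square. No such formula is available for $N\ge5$.

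Our main result holds for all $N$ and all couplings. Let $\mathcal P_N$ be the class of convex polygons whose outward normals belong to the set $\{n_j\}_{j\in\mathbb Z_N}$, where $n_j:=(\cos\frac{2\pi j}{N},\sin\frac{2\pi j}{N})$. Sides may be missing. Up to rotation, $\mathcal P_N$ contains every convex equiangular $N$-gon.

\begin{Theorem}\label{main}
Let $N\ge3$ and $\Omega\in\mathcal P_N$, and let $\Omega^*\in\mathcal P_N$ be the regular $N$-gon of the same area. Then, for every $\alpha<0$,
\[
\lambda_1^\alpha(\Omega)\le\lambda_1^\alpha(\Omega^*)\,,
\]
with equality only if $\Omega$ is a translate of $\Omega^*$.
\end{Theorem}

In the limit $\alpha\to0$ this becomes L'Huilier's inequality $|\partial\Omega|\ge|\partial\Omega^*|$. In the limit $\alpha\to-\infty$, the leading term of the eigenvalue depends only on the smallest angle~\cite{LP}. Hence the large-coupling argument of~\cite{KLV} cannot distinguish equiangular $N$-gons from one another.

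Since $N$ is arbitrary, the theorem also has a continuous consequence.

\begin{Corollary}\label{cor}
Let $\Omega\subset\Real^2$ be a bounded convex domain and $\Omega^\circ$ a disk of the same area. Then $\lambda_1^\alpha(\Omega)\le\lambda_1^\alpha(\Omega^\circ)$ for every $\alpha<0$.
\end{Corollary}

We do not prove Conjecture~\ref{conj} in full: the directions of the sides are kept fixed and convexity is assumed.

The trial function in the proof is the maximum of $2N$ rigidly moved pieces of the ground state of~$\Omega^*$. Each side of $\Omega$ receives its own amplitude. The pieces may overlap in a complicated way, but we show that the energy is bounded by a sum over sides and vertices, up to a negligible remainder. Equal amplitudes suffice at small couplings. At large couplings we let the squared amplitude grow linearly with the distance of the side from a suitable origin, and conclude by a Bonnesen-type inequality.

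Several ideas are borrowed. The treatment of level sets descends from the method of parallel coordinates~\cite{PW,FK}. Cutting and reassembling a symmetric function is in the spirit of Dubinin's dissymmetrisation~\cite{D}. The support function appears as a weight in the large-coupling argument of Pankrashkin and Popoff~\cite{PP}. Our origin is a variant of the centre of Bonnesen's minimal annulus~\cite{Bo}.

Section~\ref{sec:pre} collects the geometric facts and the properties of the ground state of~$\Omega^*$. Section~\ref{sec:trial} constructs the trial function and estimates its energy. Sections~\ref{sec:small} and~\ref{sec:large} prove Theorem~\ref{main} for small and for large couplings, respectively.

\section{Preliminaries}\label{sec:pre}

\subsection{The Robin Laplacian on a polygon}
All members of $\mathcal P_3$ are equilateral, so we assume $N\ge4$. We also assume that $\Omega$ is not a translate of $\Omega^*$. Using $\lambda_1^{\alpha/k}(k\Omega)=k^{-2}\lambda_1^\alpha(\Omega)$, we normalise
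\[
\lambda_1^\alpha(\Omega^*)=-1\,,\qquad \beta:=-\alpha>0\,,
\]
and denote by $r$ the inradius of $\Omega^*$. By~\eqref{var}, it is enough to find $u\in H^1(\Omega)$ with
\[
Q[u]:=\int_\Omega\big(|\nabla u|^2+u^2\big)-\beta\int_{\partial\Omega}u^2<0\,.
\]
For a bounded region $G$ with a distinguished part $\gamma$ of its boundary, called the wall, we write
\[
q_G[w]:=\int_G\big(|\nabla w|^2+w^2-1\big)-\beta\int_\gamma w^2\,.
\]
The wall of $\Omega$ is $\partial\Omega$, so that $Q[u]=|\Omega|+q_\Omega[u]$.

\subsection{Geometric setting}
Put $\theta:=\pi/N$, $T:=\tan\theta$ and $W:=NT$. For $f,g\in\Real^N$, let $\bar f$ be the arithmetic mean of $f$ and set
\[
D(f,g):=\frac1{\sin2\theta}\sum_j(f_{j+1}-f_j)(g_{j+1}-g_j)\,,\qquad
A(f,g):=T\sum_jf_jg_j-\frac12D(f,g)\,,
\]
with $A(f):=A(f,f)$. The support numbers $h_j:=\sup_{x\in\Omega}x\cdot n_j$ determine the side lengths
$\ell_j=(h_{j-1}+h_{j+1}-2h_j\cos2\theta)/\sin2\theta\ge0$. One has
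\begin{equation}\label{mixed}
\sum_j\ell_jg_j=2A(h,g)\,,\qquad |\Omega|=A(h)=Wr^2\,,\qquad|\partial\Omega|=2W\bar h\,.
\end{equation}
The eigenvalues of the circulant form $A$ are positive multiples of $\sin^2\theta-\sin^2k\theta$, $k\in\mathbb Z_N$. Hence exactly one of them is positive, and $A(f)=A(f-\bar f)+W\bar f^{\,2}\le W\bar f^{\,2}$. Since $\Omega$ is not regular, $\bar h>r$. The polynomial $s\mapsto A(h-s)$ therefore has two roots $0<h_-<r<h_+$, with
\[
h_++h_-=2\bar h\,,\qquad h_+h_-=r^2\,.
\]

\begin{Lemma}\label{wulff}
For $g\in\Real^N$, the possibly empty set $G:=\bigcap_j\{x\cdot n_j\le g_j\}$ satisfies $|G|\ge A(g)-W(-\bar g)_+^2$.
\end{Lemma}
\begin{proof}
Suppose that $G$ has interior points, and let $\tilde g$ be its support numbers. Then $\tilde g_j=g_j$ on the sides of positive length, so $A(g,\tilde g)=A(\tilde g)=|G|$. The reverse Cauchy--Schwarz inequality $A(g)A(\tilde g)\le A(g,\tilde g)^2$ gives $A(g)\le|G|$.

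Otherwise, let $s\ge0$ be the value at which the set defined by $g+s$ starts to have interior points. By continuity $A(g+s)\le0$. If $\bar g\ge0$, then $A(g)\le A(g+s)\le0$. If $\bar g<0$, we use $A(g)\le W\bar g^2$.
\end{proof}

\begin{Lemma}\label{bonnesen}
The origin can be chosen so that $0\le h_j-h_-\le\varkappa\,(h_+-h_-)$ for all $j$, where $\varkappa:=1.16$.
\end{Lemma}
\begin{proof}
For $N=4$ take the centre of the rectangle. Let $N\ge5$, and let $f(\varphi)$ be the support function of $\Omega$ minus that of the centred regular polygon of inradius $h_-$. Then $\int_0^{2\pi}(f^2-f'^2)=2A(h-h_-)=0$ and $\int_0^{2\pi} f=W(h_+-h_-)$. Hence
\begin{equation}\label{quad}
\int_0^{2\pi}\big((f-s)^2-f'^2\big)=2s\big(\pi s-W(h_+-h_-)\big)\,,\qquad s\in\Real.
\end{equation}
Choose the origin so as to minimise the oscillation $a$ of $f$. By Chebyshev's alternation theorem for trigonometric polynomials of degree one, $f$ takes its maximum and its minimum alternately at four points. For both $g=f-\min f$ and $g=\max f-f$ it follows that
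\[
\int_0^{2\pi}(g'^2+a^2-g^2)\ge2\int_0^{2\pi}|g'|\sqrt{a^2-g^2}\ge8\int_0^a\sqrt{a^2-x^2}\,\der x=2\pi a^2 .
\]
Thus \eqref{quad} is non-positive at $s=\min f$ and at $s=\max f$. This means that $0\le f\le\frac W\pi(h_+-h_-)$, and $W/\pi<1.16$ for $N\ge5$.
\end{proof}

\subsection{The regular polygon}
Let $U>0$ be the ground state of $\Omega^*$, normalised to $1$ at the centre, so that $\Delta U=U$. We use Cartesian coordinates $(s,z)$ in which a fundamental domain of the symmetry group is
\[
\mathcal T:=\{0<s<r,\ 0<z<Ts\}\,.
\]
We also use the rotated coordinates $\rho:=s\cos\theta+z\sin\theta$ and $y:=z\cos\theta-s\sin\theta$. The sides of $\mathcal T$ are the \emph{apothem} $z=0$, the \emph{spoke} $y=0$ and the \emph{base} $s=r$. The function $U$ is even across the first two, and $U_s=\beta U$ on the third.

We have $U\in C^2(\overline{\mathcal T})$. Only the vertex $(r,rT)$ needs a comment. Near it, $Ue^{-\beta(s+Tz)}$ satisfies Neumann conditions on both sides of an acute angle. The first singular exponent therefore exceeds~$2$, and the regularity theory of \cite[Chaps.~4 and~6]{G} applies. At the vertex, $\nabla U=\beta(1,T)U$.

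\begin{Proposition}\label{signs}
\emph{(i)} $0\le U_z\le TU_s$ and $U_s\le\beta U$ in $\mathcal T$.\quad
\emph{(ii)} $\frac12\le U_{zz}\le\frac12U$ on the apothem.
\end{Proposition}
\begin{proof}
(i) The field $X:=\nabla\log U$ satisfies $\operatorname{div}X=1-|X|^2$, and hence $\operatorname{div}(U^2\nabla X)=0$. Its normal component is constant on each side of $\mathcal T$. As $\nabla X$ is symmetric, $\partial_nX$ is normal to that side.

Let $\Pi$ be the nearest-point projection onto the triangle $\frac\beta r\overline{\mathcal T}$. This triangle has no obtuse angle, so $\Pi$ maps the line through each of its sides into that side. Therefore $Y:=X-\Pi X$ is tangential to $\partial\mathcal T$, and $\int_{\mathcal T}U^2\,\nabla X:\nabla Y=0$. Since $I-\Pi$ is firmly non-expansive, $\nabla X:\nabla Y\ge|\nabla Y|^2$. So $Y$ is constant, and being tangential it vanishes. This is (i).

(ii) For $N=4$ we have $U=\cosh(s/\sqrt2)\cosh(z/\sqrt2)$, so let $N\ge5$. The function $g:=U_{sz}$ solves $\Delta g=g$. It vanishes on the apothem and equals $\beta U_z\ge0$ on the base. A negative minimum could thus occur only inside the spoke. On the spoke,
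\[
g=\tfrac12\sin2\theta\,(U_{\rho\rho}-U_{yy})\,,\qquad
g_\rho=\tfrac12\sin2\theta\,(U_\rho-2U_{\rho yy})\,,\qquad g_y=\cos2\theta\,U_{\rho yy}\,.
\]
At the minimum $g_\rho=0$, so $g_y=\frac12\cos2\theta\,U_\rho\ge0$. This contradicts Hopf's lemma, whence $g\ge0$. Consequently $U_{zz}$ is non-decreasing along the apothem, and it equals $\frac12$ at the centre.

Next, $k:=(U_{ss}-U_{zz})/U$ solves $\operatorname{div}(U^2\nabla k)=0$, with Neumann conditions on the apothem and on the base. On the spoke $k=2\cot2\theta\,g/U\ge0$. Hence $k\ge0$ everywhere, that is, $2U_{zz}\le U$.
\end{proof}

Let $p(s)$, $F(\rho)$ and $b(z)$ be the restrictions of $U$ to the apothem, the spoke and the base. We extend $p$ and $F$ by $1$ to negative arguments. Beyond $r$ and $\rho_0:=r/\cos\theta$, respectively, we extend them as exponentials with rates $\beta$ and $\beta/\cos\theta$. Both extensions are $C^1$. Define
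\begin{equation}\label{const}
C:=\int_0^rp\,(p-p'')\,,\qquad B:=\int_0^rp'(p-p'')\,,\qquad c:=(1-\beta^2)p(r)^2=1+2B\,,
\end{equation}
and $c_0:=(1-\beta^2/\cos^2\theta)F(\rho_0)^2$.

\begin{Proposition}\label{model}
One has $p''\le p$, $F''\le F$, $0\le F'\le\beta F/\cos\theta$, $c_0\ge c$, and
\begin{equation}\label{flux}
\int_0^{\rho_0}F(F-F'')=\frac C{\cos\theta}\,,\qquad\int_0^{rT}b\,\big((1-\beta^2)b-b''\big)=CT\,.
\end{equation}
Moreover, $p\le\cosh^2(s/2)$ and $0<p'\le\frac12\sinh s$ on $(0,r]$, and
\begin{gather}
\frac1{\sqrt2}\tanh\frac r{\sqrt2}\le\beta\le\tanh\frac r2\,,\label{beta}\\
C\le C_1(r):=\frac{3r}{16}+\frac{\sinh r}4+\frac{\sinh2r}{32}\,,\qquad
C\le\sqrt2\,B+\frac r4+0.18\,.\label{Cbound}
\end{gather}
\end{Proposition}
\begin{proof}
By Proposition~\ref{signs}\,(ii), $\frac12p\le p''\le p-\frac12$ on $[0,r]$. Integration gives $\frac12(p^2-1)\le p'^2\le p^2-p$, and then $\cosh(s/\sqrt2)\le p\le\cosh^2(s/2)$. This yields the bound on $p'$, the estimate~\eqref{beta}, and $C\le\frac12\int_0^rp^2\le C_1(r)$. Furthermore,
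\[
C-\sqrt2B=\int_0^r(p-p'')(p-\sqrt2p')\le\frac12\int_0^rp\big(p-\sqrt{p^2-1}\big)\le\frac14\int_0^r\big(1+e^{-\sqrt2s}\big)\der s\le\frac r4+0.18\,.
\]

By Proposition~\ref{signs}\,(i), $U_y\le0$ with equality on the spoke, and $U_s/U\le\beta$ with equality on the base. Hence $U_{yy}\ge0$ on the spoke and $U_{ss}\ge\beta^2U$ on the base. That is, $F''\le F$ on $[0,\rho_0]$ and $b''\le(1-\beta^2)b$. So $(1-\beta^2)b^2-b'^2$ is non-decreasing, and it runs from $c$ to $c_0$. In particular $c_0\ge c>0$, so the extensions also satisfy $p''\le p$ and $F''\le F$. The bound on $F'$ follows from (i).

Finally, the tensor $(|\nabla U|^2+U^2)I-2\nabla U\otimes\nabla U$ is divergence-free, so its flux through $\partial\mathcal T$ vanishes. The $z$- and $s$-components of this Rellich identity are
\[
\cos\theta\int_0^{\rho_0}(F'^2+F^2)=\int_0^r(p'^2+p^2)+\beta\big[b^2\big]_0^{rT},\qquad
\int_0^{rT}\big(b'^2+(1-\beta^2)b^2\big)=\sin\theta\int_0^{\rho_0}(F'^2+F^2)\,.
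\]
Integration by parts turns them into~\eqref{flux}.
\end{proof}

\section{The trial function}\label{sec:trial}

We assign a number $\eta_j\ge0$ to each side, including the sides of length zero, and write
\[
m(\eta):=\frac{e^{2\beta\eta}-1}{2\beta}\,,\qquad\Gamma(\eta):=\int_0^\eta m=\frac{m(\eta)-\eta}{2\beta}\,,\qquad m_j:=m(\eta_j)\,.
\]
By convexity of $m$, $\frac12\eta^2\le\Gamma(\eta)\le\frac12\eta\,m(\eta)$. A strip with profile $p$ on $[0,r+\eta]$ has energy per unit length
\[
\mathcal C(\eta):=\int_0^{r+\eta}(p'^2+p^2-1)-\beta p(r+\eta)^2=C-r+c\,m(\eta)-\eta\,.
\]
Fix $\omega>0$ with $\beta\eta_j\le\omega$ for all $j$, and put
\begin{equation}\label{kappa}
\kappa:=\frac2\omega\tanh\frac\omega2\,,\qquad K:=c\cos^2\theta\,\Big(1-\frac\kappa2\cos^2\theta\Big).
\end{equation}

\subsection{A single vertex}
Extend $U$ from $\mathcal T$ to the plane by
\[
\Phi(s,z):=\begin{cases}
U(s,z)&\text{in }\mathcal T,\\
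p(s)&\text{if }z\le0,\\
b(z)e^{\beta(s-r)}&\text{if }s\ge r,\ 0\le z\le rT,\\
F(\rho)&\text{elsewhere.}
\end{cases}
\]
Then $\Phi$ is $C^1$, $\Phi_s=\beta\Phi$ for $s\ge r$, and $0\le\Phi_z\le T\Phi_s$ everywhere. The last property implies
\begin{equation}\label{obst}
\max\{p(s),F(\rho)\}\le\Phi\le p(s+Tz_+)\,.
\end{equation}

Consider two consecutive support lines of $\Omega$, labelled $+$ and $-$. They meet at a point $V$ and bound a sector $\Sigma\supset\Omega$. There are $N$ such pairs, and we treat them as distinct vertices even if some of the points $V$ coincide. Put $\xi:=\frac12(\eta^++\eta^-)$ and $\Delta\eta:=\eta^+-\eta^-$, and define $\Delta m$ likewise.

Attach Cartesian coordinates $(s^\pm,z^\pm)$ to each of the two lines. The $s^\pm$-axis points along the outward normal $n^\pm$, the $z^\pm$-axis points along the side towards $V$, and $V$ has the coordinates
\[
s_V^\pm=r+\eta^\pm\,,\qquad z_V^\pm=rT+\frac{\xi-\eta^\pm}T\,.
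\]
The two coordinates $\rho^\pm$ then coincide, because both run along the bisector and equal $\rho_0+\xi\cos\theta$ at $V$. We define
\[
\Phi^\pm:=\Phi(s^\pm,z^\pm)\,,\qquad v_V:=\max\{\Phi^+,\Phi^-\}\,.
\]
Outside the bounded set $\Sigma\cap\{\rho>0\}$ one has $v_V=\max\{p(s^+),p(s^-)\}$ in $\Sigma$. Let $\Sigma^L$ be the kite cut from $\Sigma$ by the normals to its sides at distance $L$ from $V$, with wall $\partial\Sigma^L\cap\partial\Sigma$. For large $L$ the quantity
\[
\mathcal V_V:=q_{\Sigma^L}[v_V]-L\,\mathcal C(\eta^+)-L\,\mathcal C(\eta^-)
\]
does not depend on $L$.

\begin{Lemma}\label{vertex}
One has
\[
\mathcal V_V\le T\sum_\pm\Big[\tfrac12(r+\eta^\pm)^2-r(C+c\,m^\pm)+(2\beta C-c\cos^2\theta)\Gamma(\eta^\pm)\Big]
+\frac{K\,\Delta\eta\,\Delta m-\frac12(\Delta\eta)^2}{\sin2\theta}\,.
\]
\end{Lemma}
\begin{proof}
\emph{Step 1: separation of the two pieces.}
Let $P:=F(\rho)$ and let $w\ge P$. Suppose that $w=P$ or $\nabla P=0$ at each point of $\partial G$ off the wall. Green's formula gives the ground-state representation
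\begin{equation}\label{gsr}
q_G[w]-q_G[P]=\int_GI(w)-\int_\gamma(w^2-P^2)(\beta-\partial_n\log P)\,,
\end{equation}
where
\[
I(w):=P^2|\nabla(w/P)|^2+(w^2-P^2)(1-F''/F)\ge0\,.
\]
We apply it to $v_V$ on $\Sigma^L$. We also apply it to $\Phi^\pm$ on the triangle
\[
G^\pm:=\{s^\pm\le s_V^\pm,\ z^\pm\ge z^\pm_V-L,\ y^\pm\le Y\}\,,
\]
with wall on the line $s^\pm=s^\pm_V$. Here $Y>0$ is so large that $\Sigma^L\subset G^\pm$.

Almost everywhere $I(v_V)\le I(\Phi^+)+I(\Phi^-)$. The weight $\beta-\partial_n\log P$ is non-negative on both lines, and it vanishes on their continuations beyond $V$, where $\rho\ge\rho_0$. Since $v_V\ge\Phi^\pm$, we obtain
\[
q_{\Sigma^L}[v_V]-q_{\Sigma^L}[P]\le\sum_\pm\big(q_{G^\pm}[\Phi^\pm]-q_{G^\pm}[P]\big)\,.
\]
The bisector $y^\pm=y_V^\pm$ splits $\Sigma^L$ into the two halves $G^\pm\cap\{y^\pm\le y^\pm_V\}$. Hence
\[
q_{\Sigma^L}[v_V]\le\mathcal H^++\mathcal H^-\,,\qquad
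\mathcal H^\pm:=q_{G^\pm}[\Phi^\pm]-q_{G^\pm\cap\{y^\pm\ge y_V^\pm\}}[P]\,.
\]

\emph{Step 2: evaluation of $\mathcal H^\pm$.}
We drop the sign and note that $y_V=(\xi\cos^2\theta-\eta)/\sin\theta$. Each of the two functions in $\mathcal H$ satisfies the Robin condition on the wall of its region, and the Neumann condition on the rest of the boundary. So each energy $q[w]$ equals $\int w(w-\Delta w)$ taken over $\{w>1\}$, minus the area of $\{w>1\}$.

The difference of the two areas is $Ls_V-\frac T2(s_V^2-y_V^2)$. The triangle $\mathcal T$ does not contribute to the integrals. The remaining contributions are as follows.
\begin{itemize}
\item The strip $z\le0$ gives $(L-z_V)(C+c\,m)$.
\item The rectangle over the base gives $CTm$, by~\eqref{flux}.
\item In the zone where $\Phi=F(\rho)$, the difference of the two regions has signed width $y_V$ for $0<\rho<\rho_0$. By~\eqref{flux} this gives $Cy_V/\cos\theta$.
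\item At $\rho=\rho_0+x\cos\theta$ with $x>0$, the signed width is $[\cos^2\theta\,(\xi-x)_+-(\eta-x)_+]/\sin\theta$, and $F(F-F'')=c_0e^{2\beta x}$. This gives $c_0[\cos^2\theta\,\Gamma(\xi)-\Gamma(\eta)]/T$.
\end{itemize}
Adding up,
\[
\mathcal H-L\,\mathcal C(\eta)=T\Big[\tfrac12(r+\eta)^2-r(C+c\,m)+2\beta C\,\Gamma(\eta)\Big]
+\frac{c\,m\,(\eta-\xi)}T-\frac T2y_V^2+\frac{c_0}T\big[\cos^2\theta\,\Gamma(\xi)-\Gamma(\eta)\big].
\]

\emph{Step 3: summation over the two signs.}
The terms $c\,m(\eta-\xi)/T$ add up to $c\,\Delta\eta\,\Delta m/(2T)$. Since $y_V^--y_V^+=\Delta\eta/\sin\theta$, we have $\frac T2\sum_\pm(y_V^\pm)^2\ge(\Delta\eta)^2/(2\sin2\theta)$. The function $x\mapsto x^{-1}\tanh x$ is decreasing on $(0,\infty)$, so
\[
\Gamma(\eta^+)+\Gamma(\eta^-)-2\Gamma(\xi)=\frac{(e^{\beta\eta^+}-e^{\beta\eta^-})^2}{4\beta^2}\ge\frac\kappa4\,\Delta\eta\,\Delta m\,.
\]
The last brackets therefore add up to at most $-\frac\kappa4\cos^2\theta\,\Delta\eta\,\Delta m-\sin^2\theta\sum_\pm\Gamma(\eta^\pm)\le0$. It remains to use $c_0\ge c$.
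\end{proof}

\subsection{Gluing the vertices}
The trial function is
\[
u:=\max_Vv_V\qquad\text{in }\Omega\,.
\]
When $\Omega$ has short sides, pieces belonging to distant vertices overlap. The next proposition shows that this costs almost nothing. Put $g:=p^2-p'^2$, so that $g(0)=1$ and $g'=2p'(p-p'')>0$ for $s>0$.

\begin{Proposition}\label{glue}
Let $\tau:=r+\bar\eta-\bar h$ and assume $\tau\le r\cos\theta$. Then
\begin{equation}\label{master}
\begin{aligned}
Q[u]\le{}&\sum_j(\ell_j-2Tr)\,\mathcal C(\eta_j)+2T\sum_j\Big[(2\beta C-c\cos^2\theta)\Gamma(\eta_j)+\tfrac12\eta_j^2\Big]\\
&+K\,D(\eta,m)-\tfrac12D(\eta,\eta)+R\,,
\end{aligned}
\end{equation}
where
\[
R:=W\int_0^r\Big[g'(s)\,(\tau-s)_+^2+4p'(s)^2(\tau-s\cos\theta)_+\Big]\der s\,.
\]
If all $\eta_j$ vanish, the inequality is strict.
\end{Proposition}
\begin{proof}
By Lemma~\ref{vertex} and $|\Omega|=Wr^2$, it suffices to prove
\begin{equation}\label{goal}
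q_\Omega[u]-\sum_j\ell_j\,\mathcal C(\eta_j)-\sum_V\mathcal V_V\le R\,.
\end{equation}

\emph{Step 1: level sets.}
For a Lipschitz function $w\ge1$, define the excess $e(w):=(|\nabla w|-p'(p^{-1}(w)))^2$, where $p^{-1}\ge0$. Assume that $w\ge p(r)$ on the wall. Since $\beta(p^2)'=2p'^2$ for $s>r$, the coarea formula gives
\begin{equation}\label{coarea}
q_G[w]=\int_Ge(w)-\beta p(r)^2|\gamma|+\int_0^\infty\Big[g'\,\big|\{w>p(s)\}\big|+2p'^2\big(\mathsf L(s)-|\gamma|\,1_{s>r}\big)\Big]\der s\,.
\end{equation}
Here $\mathsf L(s)$ is the length of the level line $\{w=p(s)\}$ in $G$ plus the length of $\gamma\cap\{w\le p(s)\}$. Put $\delta_j(s):=(r+\eta_j-s)_+$. The one-dimensional version of~\eqref{coarea} reads
\[
\mathcal C(\eta_j)=\int_0^\infty g'\delta_j+\int_0^r2p'^2-\beta p(r)^2 .
\]

Fix $s>0$ and set
\[
S_V:=\{x\in\Sigma:\ v_V\le p(s)\}\,,\qquad E:=\bigcap_VS_V=\{x\in\Omega:\ u\le p(s)\}\,.
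\]
By~\eqref{obst}, $S_V$ lies in the shifted sector $\Sigma'_V:=\bigcap_\pm\{x\cdot n^\pm\le h^\pm-\delta^\pm\}$, and the two agree outside a bounded set. Since $\nabla v_V$ lies in the cone spanned by $n^\pm$, the boundary of $S_V$ is a Lipschitz graph over the line perpendicular to the bisector. Let $a_V:=|\Sigma'_V\setminus S_V|$, and let $l_V$ be the finite amount by which $\partial\Sigma_V'$ is longer than $\partial S_V$.

Inside $\Sigma^L$, the boundary of $\Sigma'_V$ has length $2L-T(\delta^++\delta^-)$, and
\[
|\Sigma^L\setminus\Sigma'_V|=L(\delta^++\delta^-)-\frac T2\sum_\pm(\delta^\pm)^2+\frac{(\delta^+-\delta^-)^2}{2\sin2\theta}\,.
\]
The excess vanishes on the strips, and $e(u)\le\sum_Ve(v_V)$ almost everywhere in $\Omega$. We apply \eqref{coarea} to $u$ and to each $v_V$, and use~\eqref{mixed}. The left-hand side of~\eqref{goal} is then at most $\int_0^\infty(g'R_1+2p'^2R_2)\,\der s$, where
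\[
R_1:=A(h-\delta)-\sum_Va_V-|E|\,,\qquad R_2:=\Per(E)-2W(\bar h-\bar\delta)+\sum_Vl_V\,.
\]

\emph{Step 2: areas.}
We have $|E|\ge|\bigcap_V\Sigma_V'|-\sum_Va_V$. Lemma~\ref{wulff} therefore gives $R_1\le W(\bar\delta-\bar h)_+^2=W(\tau-s)_+^2$. If all $\eta_j$ vanish, then $R_1\le A(h-r+s)<0$ for small $s$. This gives the strict inequality.

\emph{Step 3: perimeters.}
Let $\hat S_V$ be the convex hull of $S_V$, and define $\hat l_V$ in the same way as $l_V$. The set $\partial\hat S_V\setminus\partial S_V$ consists of straight segments with endpoints on $\partial S_V$. Hence the boundary of any set between $S_V$ and $\hat S_V$ is at least as long as that of $\hat S_V$.

Now let $G\subset\hat S_V$ be bounded. Submodularity of the perimeter, applied to $G$ and $S_V$ in a large disk, yields $\Per(G\cap S_V)\le\Per(G)+\hat l_V-l_V$. Starting from $\hat E:=\bigcap_V\hat S_V$ and intersecting with one $S_V$ after another, we get
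\[
\Per(E)\le\Per(\hat E)+\sum_V(\hat l_V-l_V)\,.
\]

Let $\hat h(\varphi)$ be the function that coincides with the support function of $\hat S_V$ on the normal cone of each vertex $V$. Cauchy's perimeter formula gives
\[
J(s):=\int_0^{2\pi}\hat h=2W(\bar h-\bar\delta)-\sum_V\hat l_V\,.
\]
It also gives $\Per(\hat E)\le J(s)$ if $\hat E\ne\varnothing$. Thus $R_2\le(-J(s))_+$ in all cases.

To bound $J$ from below, let $o_V$ be the point with $s^+=s^-=0$. Its tangential coordinates are $z^\pm=-T\xi\le0$. Let $s\le r$. The upper bound in~\eqref{obst} and the identity $\cos2\theta+T\sin2\theta=1$ show that both points $o_V+s\,n^\pm$ belong to $S_V$. Consequently
\[
J(s)\ge2W(\bar h-r-\bar\eta)+2Ns\sin\theta=2W(s\cos\theta-\tau)\,.
\]
Since $J$ is non-decreasing, $J\ge0$ for $s\ge r$. This proves~\eqref{goal}.
\end{proof}

\section{Small couplings}\label{sec:small}

In our normalisation the strength of the coupling is measured by $r$. The dividing line between the two regimes is the sign of $\mathcal C(0)=C-r$.

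\begin{Theorem}\label{small}
If $C\le r$, then $\lambda_1^\alpha(\Omega)<\lambda_1^\alpha(\Omega^*)$. This condition holds whenever $r\le1.9$.
\end{Theorem}
\begin{proof}
Take all $\eta_j=0$. Then $\tau<0$ and $R=0$, so Proposition~\ref{glue} gives
\[
Q[u]<(C-r)\big(|\partial\Omega|-|\partial\Omega^*|\big)\le0\,.
\]
The last claim follows from~\eqref{Cbound}, because $C_1(r)/r$ is increasing and $C_1(1.9)<1.88$.
\end{proof}

\section{Large couplings}\label{sec:large}

\begin{Theorem}\label{large}
If $C>r$, then $\lambda_1^\alpha(\Omega)<\lambda_1^\alpha(\Omega^*)$.
\end{Theorem}

Together with Theorem~\ref{small}, this proves Theorem~\ref{main}. Throughout this section $C>r$. Hence $r>1.9$, and $0.616<\beta<1$ by~\eqref{beta}.

\subsection{The choice of amplitudes}
If $\beta|\partial\Omega|>|\Omega|$, then $Q[1]<0$ and there is nothing to prove. We may therefore assume
\begin{equation}\label{apriori}
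\beta\le\frac{|\Omega|}{|\partial\Omega|}=\frac{h_+h_-}{h_++h_-}<h_-\,.
\end{equation}
Introduce
\[
d:=r-h_-\,,\qquad t:=\frac{C-r}B\,,\qquad r':=\frac{r+1}4\,,\qquad\Lambda:=\sqrt2+\frac{r'}B\,.
\]
Since $r'>1/\sqrt2$, the relations \eqref{const} and~\eqref{Cbound} give
\begin{equation}\label{Lambda}
C\le\Lambda B-0.07\,,\qquad c\le\sqrt2\,\Lambda B\,,\qquad\frac{r-r'}B\le\sqrt2-t\,.
\end{equation}
In particular $0<t<\sqrt2$. As $r'/(r-r')<0.62$, we also obtain
\begin{equation}\label{tLambda}
\Lambda\le\sqrt2+0.62\,(\sqrt2-t)\,,\qquad t\Lambda\le2\,,\qquad t\Lambda^2\le2.88\,.
\end{equation}

We take the origin from Lemma~\ref{bonnesen} and define $\eta_j$ by
\[
m_j:=\varepsilon\,(h_j-h_-)\,,\qquad\varepsilon:=\frac t{r+h_-}\,.
\]
Then $0\le m_j\le m_*:=\varkappa td/h_-$. Define $\eta_*$ by $m(\eta_*)=m_*$, and take $\omega:=\beta\eta_*$ in~\eqref{kappa}. By~\eqref{apriori},
\begin{equation}\label{omega}
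e^{2\omega}-1=2\beta m_*\le2.32\,t\,(r-\beta)\,.
\end{equation}
We shall use the elementary inequality $\log(1+x)\le0.805\sqrt x$. Together with $x^2\coth^2x\le1+x^2$, it gives
\begin{equation}\label{kbound}
\kappa^{-2}\le1+\omega^2/4\le1+0.133\,(r-\beta)\,.
\end{equation}
Finally, put
\[
\beta_*:=\max\Big\{\beta+\frac1{4\sqrt2\,\kappa}\,,\ \frac1{\sqrt2\,\kappa}\Big\}\,.
\]

\begin{Lemma}\label{num}
One has $\beta_*\Lambda\,\eta_*<d$. In particular $\eta_*<d$.
\end{Lemma}

We prove this numerical fact in Subsection~\ref{ssec:num}, and first deduce the theorem from it.

\subsection{Proof of Theorem~\ref{large}}

\emph{Step 1: the remainder.}
Let $\sigma:=d/\sqrt{rh_-}$. Then $\bar h-r=\frac r2\sigma^2$ and $\bar m=td/(2h_-)$. We use Jensen's inequality, the bound $\log(1+x)\le x/\sqrt{1+x}$, and $\sqrt2\beta>0.87$. This gives
\[
\bar\eta\le\frac1{2\beta}\log\Big(1+\frac{\sqrt2\,\beta d}{h_-}\Big)\le0.76\,\sigma\,,
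\qquad\text{so}\qquad\tau\le0.76\,\sigma-0.95\,\sigma^2\le0.152\,.
\]
Thus Proposition~\ref{glue} applies, and only $s\le0.22$ contributes to $R$. In that range Proposition~\ref{model} gives $p'\le0.51s$, and $g'\le pp'\le0.52s$. Since $\tau\le\bar\eta$,
\[
R\le0.3\,W\tau_+^4\le0.01\,W\bar\eta^2\le0.01\cdot2T\sum_j\Gamma(\eta_j)\,.
\]

\emph{Step 2: reduction to functions of one variable.}
We have $D(\eta,\eta)\ge e^{-2\omega}D(\eta,m)$ and $\frac12\eta^2\le\Gamma$. By~\eqref{mixed}, $D(\eta,m)=\varepsilon\sum_j(2Th_j-\ell_j)\eta_j$. Put
\[
K_1:=K-\tfrac12e^{-2\omega}\,,\qquad K_2:=2\beta C-c\cos^2\theta+1.01\,.
\]
Regarding $\eta$ and $\Gamma$ as functions of $m$, we deduce from~\eqref{master} that
\begin{equation}\label{F12}
Q[u]\le(C-r)\frac{Wd^2}{h_-}+\sum_j\ell_jF_1(m_j)+2T\sum_jF_2(m_j)\,,
\end{equation}
where
\[
F_1(m):=c\,m-(1+\varepsilon K_1)\eta\,,\qquad F_2(m):=-r(c\,m-\eta)+K_2\Gamma+K_1(m+\varepsilon h_-)\eta\,.
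\]

\emph{Step 3: both functions are convex.}
By~\eqref{Lambda}, $c\ge1+\sqrt2(r-r')\ge r+0.7$. Then \eqref{kbound} gives $\kappa c\ge2$. Therefore
\[
\tfrac38c\le K\le c\,(1-\kappa/2)\le c-1=2B\,,\qquad\text{and so}\qquad0\le K_1\le2B\,.
\]
Since $\eta(m)$ is concave, $F_1$ is convex. For $F_2$, a direct computation gives
\begin{align*}
(1+2\beta m)^2F_2''(m)&=K_2-2\beta r+2K_1(1+\beta m-\beta\varepsilon h_-)\\
&\ge2\beta\,(C-r-K_1\varepsilon h_-)+(2K-c\cos^2\theta)+(1.01-e^{-2\omega})\,.
\end{align*}
All three brackets are non-negative. For the first one, note that $K_1\varepsilon h_-\le2B\cdot t/2=C-r$.

\emph{Step 4: conclusion.}
Both $F_i$ vanish at $0$, so $F_i(m_j)\le F_i(m_*)\,m_j/m_*$. By~\eqref{mixed},
\[
\sum_j\ell_j\frac{m_j}{m_*}=\frac{Wh_-}\varkappa\,,\qquad2T\sum_j\frac{m_j}{m_*}=\frac W\varkappa\,.
\]
Moreover, $(C-r)Wd^2/h_-=WBd\,m_*/\varkappa$ and $c\,m-\eta=2Bm+2\beta\Gamma$. Hence \eqref{F12} yields
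\[
\frac\varkappa WQ[u]\le-Bd\,m_*+K_1m_*\eta_*+(K_2-2\beta d)\Gamma(\eta_*)\le m_*(K_3\eta_*-Bd)\,,
\]
where $K_3:=K_1+\frac12(K_2-2\beta d)_+$.

We claim that $K_3\le\beta_*\Lambda B$. If $K_2\le2\beta d$, then \eqref{Lambda} gives
\[
K_3\le\frac c2(2-\kappa)\le\frac c{2\kappa}\le\frac{\Lambda B}{\sqrt2\,\kappa}\,.
\]
Otherwise, we use $\frac12(1-e^{-2\omega})\le\beta\eta_*\le\beta d$ and~\eqref{Lambda} to get
\[
K_3\le\beta C+0.005+\frac c2\cos^2\theta\,(1-\kappa\cos^2\theta)\le\beta\Lambda B+\frac c{8\kappa}\le\Big(\beta+\frac1{4\sqrt2\,\kappa}\Big)\Lambda B\,.
\]
This proves the claim, and Lemma~\ref{num} now gives $Q[u]<0$.\qed

\subsection{Proof of Lemma~\ref{num}}\label{ssec:num}
Eliminating $h_-$, we find
\[
\frac{r\eta_*}d=\frac\omega\beta+\varkappa t\,\frac{2\omega}{e^{2\omega}-1}\,.
\]
The right-hand side is a convex function of $\omega$. It is therefore bounded by its values at the two ends of the range allowed by~\eqref{omega}:
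\[
\frac{\eta_*}d\le\max\Big\{\frac{1.16\,t}r\,,\ \frac{\log(1+2.32\,t(r-\beta))}{2\beta(r-\beta)}\Big\}
\le\max\Big\{\frac{1.16\,t}r\,,\ \frac1\beta\sqrt{\frac{0.376\,t}{r-\beta}}\Big\}\,.
\]
So it suffices to check the two inequalities
\[
\text{(a)}\quad1.16\,t\Lambda\,\beta_*<r\,,\qquad\qquad\text{(b)}\quad0.376\,t\Lambda^2(\beta_*/\beta)^2+\beta<r\,.
\]

\emph{The case $r\ge3.5$.}
Here $\beta>0.697$ by~\eqref{beta}, and $\beta_*\le(\beta+0.177)/\kappa$. By \eqref{tLambda} and~\eqref{kbound}, (a) follows from $2.74\sqrt{1+0.133r}<r$. Likewise (b) follows from $1.71\,(1+0.133(r-\beta))<r-\beta$. Both inequalities hold, since $r\ge3.5$ and $r-\beta>2.5$.

\emph{The case $1.9<r\le3.5$.}
Now \eqref{omega} gives $\omega<1.18$, so $\kappa^{-1}\le1+\omega^2/12<1.12$. Hence $\beta_*\le\beta+0.2$. From~\eqref{Cbound} we have $\sqrt2B\ge C-r'$, and thus
\[
t\le\sqrt2\,\frac{C_1(r)-r}{C_1(r)-r'}\,.
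\]
The right-hand side increases with $r$, because $C_1(r)-r'$ is convex and is negative at the zero $r=\frac13$ of $r-r'$. We use the values $C_1(2.2)<2.8$, $C_1(2.4)<3.716$ and $C_1(2.6)<5$. Together with \eqref{beta} and~\eqref{tLambda}, they give the first three columns of upper bounds below.
\[
\begin{array}{c|ccc|c}
r&t&t\Lambda^2&\beta&\text{left-hand side of (b)}\\\hline
{[1.9,\,2.2]}&0.43&1.77&0.801&1.85\\
{[2.2,\,2.4]}&0.65&2.32&0.834&2.18\\
{[2.4,\,2.6]}&0.83&2.63&0.862&2.37\\
{[2.6,\,3.5]}&\sqrt2&2.88&0.942&2.54
\end{array}
\]
For the last column, note that $0.376\,M(1+0.2/\beta)^2+\beta$ is convex in $\beta$, where $M$ is the tabulated bound on $t\Lambda^2$. It is thus enough to evaluate it at $\beta=0.616$ and at the tabulated bound on $\beta$. In each row the result is smaller than~$r$, which proves~(b).

If $r\le2.6$, then $t\Lambda\le1.48$, and the left-hand side of~(a) is below $1.83$. If $r\ge2.6$, it is at most $2.32\,(\tanh\frac r2+0.2)<r$. This proves~(a).

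The last claim of the lemma follows from $\beta_*\Lambda\ge1$.\qed

\subsection{Proof of Corollary~\ref{cor}}
Let $\Omega_N\in\mathcal P_N$ be the polygon circumscribed about $\Omega$. As $N\to\infty$, we have $\Omega_N\to\Omega$ and $\Omega_N^*\to\Omega^\circ$ in the Hausdorff sense, up to translations.

The eigenvalue is continuous along such sequences of convex domains. Indeed, the radial maps onto the limit domain are uniformly bi-Lipschitz, and their derivatives converge almost everywhere to the identity. After transplantation, the coefficients in~\eqref{var} are uniformly elliptic and converge boundedly almost everywhere. Convergence of the eigenvalues then follows from the compactness of the Sobolev and trace embeddings. It remains to pass to the limit in Theorem~\ref{main}.\qed

\end{document}
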